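\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SSSS}{\mathfrak{S}}

\begin{document}

\title[Surfaces with many nodes]
{On a decic surface with $351$ nodes and other surfaces with many nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit surface of degree $10$ in $\P^3$, defined over $\Q$, whose singular locus consists of $351$ nodes. Thus the $345$ nodes of Barth's decic are not the maximum. We also construct complex surfaces of degrees $9$, $12$, $14$ and $20$ with at least $232$, $626$, $1003$ and $3070$ nodes, which exceed the examples of Labs, Sarti and Chmutov. All five surfaces are lifts of surfaces in positive characteristic whose nodes come from rational points over a finite field.
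\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A surface in $\P^3$ is called \emph{nodal} if all of its singular points are nodes, that is, ordinary double points. Let $\mu(d)$ be the maximal number of nodes of a complex nodal surface of degree $d$. The values $\mu(3)=4$ and $\mu(4)=16$ are classical. Beauville~\cite{Beauville} proved $\mu(5)=31$, and $\mu(6)=65$ is due to Barth~\cite{Barth} and to Jaffe and Ruberman~\cite{JR}. For general $d$, upper bounds were given by Varchenko~\cite{Varchenko} and Miyaoka~\cite{Miyaoka}, and a lower bound by Chmutov~\cite{Chmutov}.

In a few small degrees, surfaces with large symmetry groups have more nodes than Chmutov's (see Labs~\cite{LabsThesis} for a survey). Two famous examples are icosahedral. One is the decic with $345$ nodes published by Barth~\cite{Barth} in 1996. The other is the dodecic with $600$ nodes, which was announced by Goryunov and constructed by Sarti~\cite{Sarti}. In degree $9$, Labs~\cite{LabsThesis} found a surface with $226$ nodes and dihedral symmetry. It has been an open question whether these surfaces attain the maximum.

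In this paper we show that none of the three does.

\begin{theorem}\label{thm:main}
We have
$$
\mu(9)\ge 232,\quad \mu(10)\ge 351,\quad \mu(12)\ge 626,\quad \mu(14)\ge 1003,\quad \mu(20)\ge 3070.
$$
\end{theorem}

Table~\ref{table:bounds} compares these numbers with the best bounds we know of in the literature. We do not determine $\mu(d)$ itself in any of these degrees.

\begin{table}[ht]
\begin{tabular}{l|ccccc}
$d$ & $9$ & $10$ & $12$ & $14$ & $20$\\
\hline
previous lower bound & $226$ \cite{LabsThesis} & $345$ \cite{Barth} & $600$ \cite{Sarti} & $949$ \cite{Chmutov} & $2926$ \cite{Chmutov}\\
Theorem~\ref{thm:main} & $232$ & $351$ & $626$ & $1003$ & $3070$\\
upper bound \cite{Miyaoka, Varchenko} & $246$ & $360$ & $645$ & $1051$ & $3208$
\end{tabular}
\medskip
\caption{Bounds for $\mu(d)$}\label{table:bounds}
\end{table}

The decic has a short equation. Let $E_1,\dots,E_4$ be the elementary symmetric polynomials in $y_1,\dots,y_4$. We put $w=E_1/4$ and
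\begin{equation}\label{eq:G}
G=8wE_4-(E_2-10w^2)E_3+w\,(E_2^2-16w^2E_2+52w^4).
\end{equation}

\begin{theorem}\label{thm:decic}
Let $F\in\Z[x_0,x_1,x_2,x_3]$ be the form of degree $10$ obtained from $G$ by the substitution
$$
y_1=x_1^2,\quad y_2=x_2^2,\quad y_3=x_3^2,\quad y_4=4x_0^2-x_1^2-x_2^2-x_3^2,\quad w=x_0^2.
$$
Then the complex surface $F=0$ has exactly $351$ singular points, and all of them are nodes.
\end{theorem}

Our starting point is the surface
\begin{equation}\label{eq:Phi}
\Phi_\varepsilon=\sum_{i=1}^4x_i^{q+1}-\varepsilon\Bigl(\sum_{i=1}^4x_i^2\Bigr)^{(q+1)/2}=0\qquad(\varepsilon=\pm1)
\end{equation}
over a finite field $\F_q$ of odd order. Its equation is the difference of a Hermitian form and a power of a quadratic form, and it has a node at about half of the points of $\P^3(\F_q)$. For large $q$ this exceeds Miyaoka's bound, so the nodes cannot all be lifted to characteristic $0$. Among the forms invariant under a finite group, however, a whole orbit of nodes is preserved at the cost of one condition. For a suitable group, only a few small orbits have to be given up. In degrees $12$, $14$ and $20$ there is a second step. We divide the lifted surface by a reflection, and then take the double cover branched along the invariant quadric in place of the mirror. Applied to Sarti's dodecic, this operation destroys $40$ nodes and creates $66$.

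Several of the tools are known. Squaring the coordinates to multiply nodes is a device of Segre~\cite{Segre}, used also by Barth~\cite{Barth} and Endra\ss~\cite{Endrass}, and our second step is a variant of it. Singular hypersurfaces defined by invariants of reflection groups were studied by Goryunov~\cite{Goryunov}, Sarti~\cite{Sarti} and Bonnaf\'e~\cite{Bonnafe}. For lifting examples from finite fields, see Schreyer~\cite{Schreyer} and von Bothmer~\cite{Bothmer}. Labs~\cite{LabsSeptic}, and recently Borisov and Rito~\cite{BR}, found singular surfaces by computer searches over finite fields followed by a lifting. In our construction the search is replaced by the formula~\eqref{eq:Phi}.

The paper is organized as follows. Section~\ref{sec:reduction} contains three lemmas on nodes in positive and mixed characteristic. In Section~\ref{sec:decic} we prove Theorem~\ref{thm:decic}. In Section~\ref{sec:nonic} we construct the surface of degree $9$. Section~\ref{sec:reflection} treats the degrees $12$, $14$ and $20$ by means of the reflection groups of types $F_4$ and $H_4$. All the numerical data needed for the proofs are given in the text.

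\section{Nodes and reduction modulo $p$}\label{sec:reduction}
Let $p$ be an odd prime. We fix an isomorphism of fields $\overline{\Q}_p\cong\C$, by which a nodal surface over $\Q_p$ gives a complex nodal surface with the same number of nodes. Singular points are always counted over an algebraic closure.

Let $f$ be a form in four variables over a field of characteristic $\ne2$. At a singular point $x$ of the surface $f=0$, the $4\times4$ Hessian matrix of $f$ annihilates $x$ by Euler's formula. Hence its rank is at most $3$, and $x$ is a node if and only if the rank is $3$.

\begin{lemma}\label{lem:frob}
Let $q$ be a power of $p$, and put $m=(q+1)/2$.
\begin{itemize}
\item[(1)] Let $Q$ be a non-degenerate quadratic form in four variables over $\overline{\F}_p$, and let $c,c_1,\dots,c_4$ be non-zero constants. Then the surface $\sum c_ix_i^{q+1}-cQ^m=0$ is nodal.
\item[(2)] Every $x\in\F_q^4$ with $(\sum x_i^2)^{m-1}=\varepsilon$ gives a node of the surface~\eqref{eq:Phi}.
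\end{itemize}
\end{lemma}

\begin{proof}
Write $Q={}^txAx$ with $A$ symmetric. Since $2m=q+1=1$ in $\F_p$, the gradient of the form in (1) is
$$
(c_ix_i^q)_{i}-cQ^{m-1}Ax.
$$
If this vector and $Q(x)$ both vanish, then $x=0$. Hence $Q\ne0$ at every singular point. The Hessian matrix is
$$
-cQ^{m-2}\bigl(QA-(Ax)\,{}^t(Ax)\bigr).
$$
Where $Q\neq 0$, it differs from an invertible matrix by a matrix of rank $1$, and so its rank is at least $3$. This proves (1). In the situation of (2), we have $x_i^q=x_i$ and $\varepsilon Q^{m-1}=1$. Therefore $\Phi_\varepsilon$ and its gradient vanish at $x$.
\end{proof}

\begin{remark}
The surface~\eqref{eq:Phi} is doubly covered by the locus of those points of a quadric in $\P^4$ that are orthogonal to their Frobenius images. Varieties defined by such conditions go back to Deligne and Lusztig~\cite{DL}.
\end{remark}

\begin{lemma}\label{lem:nodal}
Let $f$ be a form over $\Z_p$ whose reduction $\bar f$ defines a nodal surface. Then the surface $f=0$ is nodal, and reduction maps its nodes injectively to the nodes of $\bar f=0$.
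\end{lemma}

\begin{proof}
Write a singular point of $f=0$ with coordinates in the ring of integers of a finite extension of $\Q_p$, one of them being $1$. Its reduction is a singular point of $\bar f=0$. Hence some $3\times3$ minor of the Hessian matrix is a unit, and the point is a node. In an affine chart, a node of $\bar f=0$ is a simple solution of the three equations $\nabla\bar f=0$. By the uniqueness in Hensel's lemma, at most one solution of $\nabla f=0$ reduces to it.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $W$ be a finite subgroup of $\GL_4(\Z_p)$, and let $f_0,g_1,\dots,g_n$ be $W$-invariant forms of the same degree over $\Z_p$. Suppose that $\bar f_0=0$ is a nodal surface, that $P_1,\dots,P_n\in\P^3(\F_p)$ are nodes of it, and that
\begin{equation}\label{eq:det}
\det\bigl(\bar g_j(P_i)\bigr)\ne0.
\end{equation}
Then the orbits $WP_1,\dots,WP_n$ are distinct, and there exists a $W$-invariant form $f\equiv f_0 \bmod p$ over $\Z_p$ such that $f=0$ is nodal and every point of these orbits is the reduction of a node of $f=0$.
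\end{lemma}

\begin{proof}
Two points in the same orbit would give proportional rows in~\eqref{eq:det}, so the orbits are distinct. Put $f_t=f_0+\sum t_jg_j$. For each $i$, choose a standard affine chart containing $P_i$, and let $z_i$ be a variable point of this chart. Consider the $4n$ equations
$$
\nabla f_t(z_i)=0,\qquad f_t(z_i)=0\qquad(i=1,\dots,n)
$$
in the $4n$ coordinates of $(z_1,\dots,z_n,t)$. Modulo $p$, they have the solution $z_i=P_i$, $t=0$. Since $\nabla \bar f_0(P_i)=0$, the Jacobian matrix at this solution is block triangular. Its diagonal blocks are the affine Hessian matrices of $\bar f_0$ at the $P_i$ and the matrix $(\bar g_j(P_i))$, all of which are invertible. By Hensel's lemma the solution lifts to $\Z_p$. The resulting form $f=f_t$ is $W$-invariant, and hence the surface $f=0$ is singular at all points of the orbits $Wz_i$. It is nodal by Lemma~\ref{lem:nodal}.
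\end{proof}

\section{Proof of Theorem~\ref{thm:decic}}\label{sec:decic}
Let $X$ be the decic $F=0$, and let $Y$ be the quintic $G=0$. The group $\SSSS_4$ acts on $Y$ by permuting $y_1,\dots,y_4$. We use $(w:y_1:y_2:y_3)$ as homogeneous coordinates, so that $X$ is the pull-back of $Y$ by the map that squares the coordinates.

Let $P$ be a point at which exactly $j$ of $w,y_1,y_2,y_3$ vanish, and let $L$ be the linear subspace defined by these $j$ coordinates. The chain rule gives the following rule of Segre.
\begin{itemize}
\item[($*$)] The $2^{3-j}$ points over $P$ are singular points of $X$ if and only if $G|_L$ vanishes at $P$ together with its first derivatives.
\end{itemize}

\subsection{Singular points of the quintic}
We work in the chart $w=1$, where $E_1=4$. Let $t$ be one of the two roots $-1\pm\sqrt2$ of $t^2+2t-1$. Using $t^2=1-2t$, $t^3=5t-2$ and $t^4=5-12t$, we obtain the identity
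\begin{equation}\label{eq:identity}
G=8\prod_{i=1}^4(t-y_i)+(E_2-8t-10)(E_2-E_3+24t-14).
\end{equation}
At the point
$$
(y_1,y_2,y_3,y_4)=\bigl(t,\;t,\;2-t+\sqrt{-8},\;2-t-\sqrt{-8}\bigr),
$$
we have $E_2=8t+10$ and $E_3=32t-4$. Thus each of the two terms of~\eqref{eq:identity} has two vanishing factors, and $Y$ is singular at this point. The two values of $t$ give two $\SSSS_4$-orbits of $12$ points each.

Next consider the line $(a,a,b,b)$ with $a+b=2$. On this line we have $E_2=4+2ab$, $E_3=4ab$, $E_4=a^2b^2$, and
$$
G=4(ab+1)^2.
$$
The line is the fixed locus of the transpositions $(12)$ and $(34)$, so the derivatives of $G$ in the directions $(1,-1,0,0)$ and $(0,0,1,-1)$ vanish along it. Therefore $Y$ is singular at $a=1+\sqrt2$, $b=1-\sqrt2$. This gives an orbit of $6$ points.

We have found $30$ singular points of $Y$, none of which lies on $wy_1y_2y_3=0$.

\subsection{The coordinate planes}
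On the line $(t,t,4-2t,0)$ in the chart $w=1$, we have $E_2=8t-3t^2$, $E_3=4t^2-2t^3$, $E_4=0$, and
$$
G=(13-6t)(t^2-2t+2)^2.
$$
This line is fixed by $(12)$. As above, it follows that the plane section $Y\cap\{y_4=0\}$ is singular at the points with $t=1\pm\sqrt{-1}$. Permuting $y_1,y_2,y_3$, we obtain $6$ singular points of this section. By symmetry, each of the sections $Y\cap\{y_k=0\}$ with $k=1,2,3$ has $6$ singular points at which the other coordinates are non-zero.

On the plane $w=0$, we have $y_4=-y_1-y_2-y_3$ and
\begin{equation}\label{eq:infinity}
G=-E_2E_3=-\tfrac12\,(y_1^2+y_2^2+y_3^2+y_4^2)(y_1+y_2)(y_1+y_3)(y_2+y_3).
\end{equation}
This curve consists of a conic and three lines. The components meet at the $3$ points obtained by permuting $(1,1,-1,-1)$ and at the $6$ points obtained by permuting $(1,-1,\sqrt{-1},-\sqrt{-1})$. Moreover, \eqref{eq:infinity} vanishes at the three vertices of the coordinate tetrahedron that lie on $w=0$.

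By ($*$), the number of singular points of $X$ is at least
$$
8\cdot30+4\cdot(3\cdot6+9)+3=351.
$$

\subsection{Reduction modulo $3$}
Newton's formula reads
$$
\sum y_i^5=E_1^5-5E_1^3E_2+5E_1E_2^2+5E_1^2E_3-5E_2E_3-5E_1E_4.
$$
Since $E_1\equiv w \bmod 3$, comparison with~\eqref{eq:G} gives $G\equiv-(w^5+\sum y_i^5) \bmod 3$. Hence the reduction $\bar X$ of $X$ is
$$
x_0^{10}+x_1^{10}+x_2^{10}+x_3^{10}+u^5=0,\qquad u=x_0^2-x_1^2-x_2^2-x_3^2.
$$
By Lemma~\ref{lem:frob}\,(1) with $q=9$ and Lemma~\ref{lem:nodal}, the surface $X$ is nodal. This already proves $\mu(10)\ge351$.

It remains to show that $X$ has no further nodes. A node of $\bar X$ has exactly two representatives with $u=1$, and these are characterized by $x_0^9=-x_0$ and $x_i^9=x_i$ for $i=1,2,3$. Write $x_0=\theta\xi$, where $\theta^8=-1$. Then the conditions become
$$
\theta^2\xi^2-x_1^2-x_2^2-x_3^2=1,\qquad(\xi,x_1,x_2,x_3)\in\F_9^4.
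$$
The discriminant $-\theta^2$ of this quadratic form is a non-square in $\F_9$, so the equation has $9^3+9$ solutions (see~\cite[Theorem~6.26]{LN}). Hence $\bar X$ has $369$ nodes.

Eighteen of these nodes have exactly two vanishing coordinates. Indeed, up to permutations of $x_1,x_2,x_3$, they are the $2$ points with $x_0=x_3=0$, $x_1^2=x_2^2=1$, and the $4$ points with $x_2=x_3=0$, $x_1^4=-1$, $x_0^2=1+x_1^2$.

Suppose that a node of $X$ reduces to one of these $18$ points. By the injectivity in Lemma~\ref{lem:nodal}, it is fixed by the sign changes of the two coordinates in question, and so these two coordinates vanish at it. By ($*$), the restriction of $G$ to an edge of the coordinate tetrahedron then has a multiple zero. On the edge $w=y_3=0$, however,
$$
G=-y_1y_2(y_1+y_2)(y_1^2+y_1y_2+y_2^2)
$$
has simple zeros. On the edge $y_2=y_3=0$ we have $E_2=4w^2-(y_1-2w)^2$, and
$$
G=w\,\bigl(((y_1-2w)^2+4w^2)^2-12w^4\bigr)
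$$
also has simple zeros. The other four edges are obtained from these by symmetry. Therefore $X$ has at most $369-18=351$ nodes, and Theorem~\ref{thm:decic} is proved. \qed

\section{A surface of degree $9$ from characteristic $17$}\label{sec:nonic}
The reduction of the quintic $Y$ is $\sum y_i^m+E_1^m=0$ with $m=(q+1)/2$ and $q=9$. In this section we use the same equation with $q=17$. We put
$$
f_0=y_1^9+y_2^9+y_3^9+y_4^9+E_1^9,
$$
which is invariant under $\SSSS_4$.

\begin{lemma}\label{lem:17}
In characteristic $17$, the surface $f_0=0$ is nodal. Its nodes are the points with $E_1=3$ and $y_1,\dots,y_4\in\{\pm1,\pm2,\pm4,\pm8\}$.
\end{lemma}

\begin{proof}
A point is singular if and only if $y_i^8=-E_1^8$ for all $i$. Then $E_1\ne0$, and we normalize the coordinates by $E_1=3$. Since $3^8=-1$, the condition becomes $y_i^8=1$. The Hessian form in the chart $E_1=3$ is the restriction of $72\sum v_i^2/y_i$ to the hyperplane $\sum v_i=0$. The orthogonal complement of this hyperplane is spanned by $(y_1,\dots,y_4)$, which does not lie in the hyperplane. Hence the restriction is non-degenerate.
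\end{proof}

\begin{proposition}\label{prop:nonic}
There exists a complex nodal surface of degree $9$ with at least $232$ nodes.
\end{proposition}

\begin{table}[ht]
$$
\begin{array}{r|l|l|c}
i & \multicolumn{1}{c|}{P_i} & \multicolumn{1}{c|}{(a,b,c)} & |\SSSS_4P_i|\\
\hline
1&(1,2,4,-4)&(3,3,2)&24\\
2&(1,2,8,-8)&(6,-5,8)&24\\
3&(-1,4,2,-2)&(-8,5,-1)&24\\
4&(8,-4,-2,1)&(-4,7,-4)&24\\
5&(-1,4,8,-8)&(0,-5,1)&24\\
6&(1,1,2,-1)&(1,-3,-2)&12\\
7&(-1,-1,1,4)&(-5,-3,4)&12\\
8&(-1,-1,-4,-8)&(6,-8,-2)&12\\
9&(2,2,-2,1)&(-2,5,-8)&12\\
10&(-2,-2,8,-1)&(2,-8,2)&12\\
11&(-4,-4,2,-8)&(-3,-2,-1)&12\\
12&(4,4,-1,-4)&(-3,3,-4)&12\\
13&(-8,-8,4,-2)&(7,1,-2)&12\\
14&(2,2,8,8)&(-4,-3,1)&6\\
15&(1,1,-8,-8)&(-1,-7,-4)&6\\
16&(-2,-2,-2,-8)&(-8,-2,-4)&4
\end{array}
$$
\caption{Sixteen orbits of nodes in characteristic $17$}\label{table:nonic}
\end{table}

\begin{proof}
Table~\ref{table:nonic} lists sixteen nodes $P_i$ given by Lemma~\ref{lem:17}, with the values $(a,b,c)$ of $(E_2,E_3,E_4)$ in $\F_{17}$. Their orbits contain
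$$
5\cdot24+8\cdot12+2\cdot6+4=232
$$
points. Consider the sixteen monomials
$$
1,\ a,\ b,\ a^2,\ c,\ ab,\ a^3,\ b^2,\ ac,\ a^2b,\ bc,\ a^4,\ a^2c,\ ab^2,\ a^3b,\ b^3.
$$
As polynomials in the $y_i$ they have degree at most $9$. Multiplying them by powers of $E_1/3$, we obtain $\SSSS_4$-invariant forms $g_1,\dots,g_{16}$ of degree $9$ over $\Z_{17}$, which take the same values as the monomials at the $P_i$.

Form the matrix over $\F_{17}$ whose $j$th row is $(g_j(P_1),\dots,g_j(P_{16}))$. Subtracting from each row a linear combination of the preceding rows, we arrive at the triangular matrix in Table~\ref{table:echelon}. Its determinant is $1$. The assertion now follows from Lemma~\ref{lem:lift}.
\end{proof}

\begin{table}[ht]
{\small
\setlength{\arraycolsep}{2.5pt}
$$
\left[\begin{array}{*{16}{r}}
1&1&1&1&1&1&1&1&1&1&1&1&1&1&1&1\\
&3&6&-7&-3&-2&-8&3&-5&-1&-6&-6&4&-7&-4&6\\
&&1&8&1&0&1&-3&0&-8&-4&1&3&-2&2&-6\\
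&&&-6&0&-7&2&3&6&-5&7&2&1&4&-8&7\\
&&&&3&-2&2&-8&-8&2&2&7&-8&6&3&-4\\
&&&&&2&-3&1&8&7&-5&-3&-2&3&3&-3\\
&&&&&&5&5&-1&-1&-4&-8&-7&-7&3&-4\\
&&&&&&&-1&0&-1&7&0&1&-6&-3&-2\\
&&&&&&&&1&5&-1&-4&2&5&1&5\\
&&&&&&&&&-7&8&0&7&-7&-5&-4\\
&&&&&&&&&&1&0&-1&7&-7&8\\
&&&&&&&&&&&6&5&-1&3&2\\
&&&&&&&&&&&&-3&2&6&6\\
&&&&&&&&&&&&&6&5&5\\
&&&&&&&&&&&&&&-6&7\\
&&&&&&&&&&&&&&&7
\end{array}\right]
$$
}
\caption{The matrix $(g_j(P_i))$ after row reduction over $\F_{17}$}\label{table:echelon}
\end{table}

\section{Surfaces of degrees $12$, $14$ and $20$}\label{sec:reflection}
\subsection{The reflection groups}
Let $e_1,\dots,e_4$ be the standard basis, and put $Q=x_1^2+\dots+x_4^2$. We start with the $24$ vectors $\pm e_i$ and $\frac12(\pm1,\pm1,\pm1,\pm1)$. Adding the $24$ vectors $\pm e_i\pm e_j$ with $i<j$, we obtain the root system $F_4$. Adding instead the $96$ even permutations of $\frac12(\pm\tau,\pm1,\pm\tau^{-1},0)$, where $\tau^2=\tau+1$, we obtain the root system $H_4$. Let $W$ be the group generated by the reflections in the roots. We consider the following three cases, in each of which $d=p+1$.
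$$
\begin{array}{c|ccccc}
d&p&\text{type}&|W|&\tau\bmod p&\varepsilon\\
\hline
12&11&H_4&14400&8&1\\
14&13&F_4&1152&&-1\\
20&19&H_4&14400&5&1
\end{array}
$$
For $H_4$ we take $\tau\in\Z_p$ with the indicated residue. In all cases $W$ is a subgroup of $\GL_4(\Z_p)$ of order prime to $p$.

Let $\Gamma$ be the set of roots of length $1$. As a set of unit quaternions, $\Gamma$ is the binary tetrahedral group in the case $F_4$ and the binary icosahedral group in the case $H_4$. The group $W$ contains the left and the right multiplications by the elements of $\Gamma$ (see Sarti~\cite[Section~3]{Sarti}). In particular, $W$ contains $-1$ and is transitive on $\Gamma$.

\begin{lemma}\label{lem:orbit}
Let $x\in\F_p^4$ satisfy $Q(x)\ne0$. The stabilizer $W_x$ of $x$ is generated by the reflections in the roots that are orthogonal to $x$ modulo $p$. The orbit of $x$ in $\P^3(\F_p)$ consists of $|W|/(2|W_x|)$ points. If exactly $\nu$ elements of $\Gamma$ are orthogonal to $x$, then the proportion of these points lying on $x_4=0$ is $\nu/|\Gamma|$.
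\end{lemma}

\begin{proof}
By averaging a lift of $x$ over $W_x$, we obtain a vector in $\Z_p^4$ with the same stabilizer. In characteristic $0$, the stabilizer of a vector in a finite reflection group is generated by reflections (Steinberg~\cite[Theorem~1.5]{Steinberg}). This proves the first assertion. An element of $W$ that preserves the line spanned by $x$ sends $x$ to $\pm x$, because $Q(x)\neq 0$. Since $-1\in W$, the second assertion follows. For the third, we count in two ways the orthogonal pairs consisting of a point of the orbit and an element of $\Gamma$.
\end{proof}

\subsection{Lifting the invariant surfaces}
Let $\Phi_\varepsilon$ be the form~\eqref{eq:Phi} with $q=p$. Each vector $x$ in Table~\ref{table:orbits} satisfies $Q(x)^{(p-1)/2}=\varepsilon$, and hence gives a node of $\Phi_\varepsilon=0$ by Lemma~\ref{lem:frob}\,(2). The fourth column lists, up to scalars, all the roots orthogonal to $x$ modulo $p$. The last three columns follow from it by Lemma~\ref{lem:orbit}.

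\begin{table}[ht]
{\small
$$
\begin{array}{c|l|c|l|c|c|c}
d&\multicolumn{1}{c|}{x}&Q(x)&\multicolumn{1}{c|}{\text{orthogonal roots}}&|W_x|&\text{orbit}&\text{on }x_4=0\\
\hline
12&(5,4,2,0)&1&e_4,\ (1,1,1,\pm1),&12&600&40\\
&&&\quad(\tau,-1,-\tau^{-1},0)&&&\\
\hline
14&(1,2,4,0)&8&e_4&2&288&24\\
&(1,3,5,5)&8&e_3-e_4&2&288&0\\
&(1,1,3,0)&11&e_1-e_2,\ e_4&4&144&12\\
&(1,1,4,0)&5&e_1-e_2,\ e_4&4&144&12\\
&(1,1,1,2)&7&e_i-e_j\ \ (i<j\le3)&6&96&0\\
\hline
20&(1,2,0,0)&5&e_3,\ e_4&4&1800&60\\
&(1,1,-2,0)&6&e_4,\ (1,1,1,\pm1)&6&1200&60
\end{array}
$$
}
\caption{Orbits of nodes of $\Phi_\varepsilon=0$}\label{table:orbits}
\end{table}

\begin{proposition}\label{prop:invariant}
For $d=12$, $14$, $20$, there exists a $W$-invariant form $f\equiv\Phi_\varepsilon \bmod p$ over $\Z_p$ such that the surface $f=0$ has at least $560$, $912$, $2880$ nodes with $x_4Q\ne0$, respectively.
\end{proposition}

\begin{proof}
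The form $\sum x_i^{p+1}$ is the inner product of $x$ with its Frobenius image. Hence $\Phi_\varepsilon$ is invariant under all orthogonal matrices over $\F_p$. Averaging a lift of $\Phi_\varepsilon$ over $W$, we obtain a $W$-invariant lift $f_0$. We apply Lemma~\ref{lem:lift} to $f_0$ and the points in Table~\ref{table:orbits}. For this we have to choose invariants $g_j$ satisfying~\eqref{eq:det}.

For $d=12$, we take $g_1=Q^6$.

For $d=20$, we take $g_1=Q^{10}$ and $g_2=Q\sum(r\cdot x)^{18}$, where the sum runs over the $60$ pairs $\pm r$ of roots. On $\F_{19}^4$ this sum counts the pairs that are not orthogonal to $x$. Hence the two rows of the matrix are $5\cdot(1,58)$ and $6\cdot(1,57)$, which are linearly independent over $\F_{19}$.

For $d=14$, we use the sums over the long roots
$$
I_k=\sum_{i<j}\bigl((x_i+x_j)^k+(x_i-x_j)^k\bigr)\qquad(k=6,8,12),
$$
and take $Q^7$, $Q^4I_6$, $QI_6^2$, $Q^3I_8$, $QI_{12}$ as $g_1,\dots,g_5$. The values of $(I_6,I_8,I_{12})$ in $\F_{13}$ at the five points are
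$$
(2,6,12),\quad(-3,1,11),\quad(5,3,11),\quad(5,0,11),\quad(3,5,9).
$$
After each row is divided by the value of $Q^7$, the matrix becomes
$$
\left[\begin{array}{rrrrr}
1&3&9&6&1\\
1&2&4&1&2\\
1&1&1&1&2\\
1&-1&1&0&2\\
1&-2&4&2&4
\end{array}\right].
$$
Its determinant is $82$, which is not divisible by $13$.

Thus all the orbits in Table~\ref{table:orbits} lift to nodes of an invariant surface $f=0$. If $x_4Q$ does not vanish at the reduction of a node, then it does not vanish at the node. Hence the number of nodes with $x_4Q\ne0$ is at least $600-40$, $960-48$ and $3000-120$, respectively.
\end{proof}

\subsection{Exchanging a mirror for the quadric}
Let $f$ be as in Proposition~\ref{prop:invariant}. Since $W$ contains the reflection in $e_4$, we can write $f=h(x_1,x_2,x_3,x_4^2)$ with a polynomial $h(x_1,x_2,x_3,u)$. We put $s=x_1^2+x_2^2+x_3^2$, and define a new form of degree $d$ by
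$$
f^*(x_0,x_1,x_2,x_3)=h(x_1,x_2,x_3,\,x_0^2-s).
$$

\begin{proposition}\label{prop:exchange}
The surface $f^*=0$ is nodal. If $f=0$ has $n$ nodes with $x_4Q\ne0$, then $f^*=0$ has at least $n+d(d-1)/2$ nodes.
\end{proposition}

\begin{proof}
The substitution $x_4^2=x_0^2-s$ turns $Q$ into $x_0^2$. Hence
$$
f^*\equiv-\varepsilon x_0^{p+1}+x_1^{p+1}+x_2^{p+1}+x_3^{p+1}+(x_0^2-s)^{(p+1)/2}\mod p,
$$
and the first assertion follows from Lemmas~\ref{lem:frob}\,(1) and~\ref{lem:nodal}. In the rest of the proof we work over $\C$.

The affine cones $f=0$ and $f^*=0$ map to the affine hypersurface $h=0$ by $u=x_4^2$ and $u=x_0^2-s$, respectively. Both maps are \'etale double covers over $u(u+s)\ne0$. Let $\Sigma$ be the set of singular points of $h=0$ with $u\ne0$ and $u+s=1$. A node of $f=0$ with $x_4Q\neq0$ has exactly two representatives with $Q=1$, and so $2n=2|\Sigma|$. In the same way, normalizing by $x_0^2=1$, we see that $f^*=0$ has exactly $|\Sigma|=n$ nodes with $x_0(x_0^2-s)\ne0$.

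Next we look at the plane $x_0=0$. The restriction of $f$ to the quadric $Q=0$ is non-zero, since otherwise $x_0^2$ would divide $f^*$. The quadric is $\P^1\times\P^1$, and the left and right multiplications by $\Gamma$ act on the two factors separately. Therefore this restriction belongs to $V^\Gamma\otimes V^\Gamma$, where $V$ is the space of binary forms of degree $d$. By Klein~\cite{Klein}, the invariants of the binary icosahedral group are generated in degrees $12$, $20$, $30$, and those of the binary tetrahedral group in degrees $6$, $8$, $12$. In each of our three cases $V^\Gamma$ is thus spanned by a single form. Its zeros are simple: they are the vertices of an icosahedron for $d=12$, of a dodecahedron for $d=20$, and of an octahedron and the dual cube for $d=14$. It follows that the curve $f=Q=0$ consists of $d$ distinct lines from each ruling. (For $d=12$ this was shown by Sarti~\cite[(5.5)]{Sarti}.)

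The projection from $(0:0:0:1)$ makes the quadric a double plane branched along the conic $s=0$. It maps the $d$ lines of one ruling to $d$ distinct tangent lines of this conic. The form $f^*(0,x_1,x_2,x_3)=h(x_1,x_2,x_3,-s)$ of degree $d$ vanishes on these tangent lines, and hence defines their union. No three tangent lines of a smooth conic are concurrent, so this plane curve has $d(d-1)/2$ singular points. Since $\partial f^*/\partial x_0$ vanishes identically on $x_0=0$, they are singular points of the surface $f^*=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The cases $d=9$ and $d=10$ are Proposition~\ref{prop:nonic} and Theorem~\ref{thm:decic}. Propositions~\ref{prop:invariant} and~\ref{prop:exchange} give
$$
\mu(12)\ge560+66=626,\qquad\mu(14)\ge912+91=1003,
$$
and $\mu(20)\ge2880+190=3070$. \qed

\begin{remark}
For $d=12$, the surface $f=0$ is a member of the $W$-invariant pencil with at least $600$ nodes. By the list of the singular members in~\cite{Sarti}, it is Sarti's dodecic. An equation of a dodecic with at least $626$ nodes is therefore obtained from the equation in~\cite{Sarti} by a single substitution of the form $x_4^2\mapsto x_0^2-x_1^2-x_2^2-x_3^2$.
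\end{remark}

\end{document}
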